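\documentclass[12pt,reqno]{amsart}

\usepackage{fullpage,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}[lemma]{Corollary}

\newcommand{\eps}{\varepsilon}
\newcommand{\bH}{\mathbf H}
\newcommand{\bI}{\mathbf I}
\newcommand{\E}{\mathbb E}

\title{An Almost Linear Bound in Waring's Problem for Non-Integer Exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $c$ be a large real number that is not an integer. We prove that the inequality
\[ \left| x_1^c + x_2^c + \dots + x_s^c - N \right| < \eps \]
is soluble in positive integers for all large $N$ once $s \ge C_0c(\log\log c)^2$, where $C_0$ is an absolute constant. Every large integer is also a sum of that many Piatetski-Shapiro numbers $\lfloor x^c \rfloor$. At least $c$ variables are necessary, and the earlier bounds had order $c\log c$.
\end{abstract}

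\maketitle

\section{Introduction}

Fix a real number $c>1$ that is not an integer. In the 1930's, B.I. Segal \cite{Se34} began the study of Waring's problem with exponent $c$. The problem has two forms: the inequality
\begin{equation}\label{eq:i.1}
\big| x_1^c + x_2^c + \dots + x_s^c - N \big| < \eps
\end{equation}
and the equation
\begin{equation}\label{eq:i.2}
\lfloor x_1^c \rfloor + \lfloor x_2^c \rfloor + \dots + \lfloor x_s^c \rfloor = N,
\end{equation}
both in positive integers. Let $G(c)$ be the least $s$ such that, for each $\eps>0$, \eqref{eq:i.1} is soluble for all large real $N$. Let $G^*(c)$ be the least $s$ such that \eqref{eq:i.2} is soluble for all large integers $N$. A count of the available sums shows that neither is smaller than $c$.

Piatetski-Shapiro \cite{PS52} proved in 1952 that $4c\log c+O(c\log\log c)$ variables suffice in \eqref{eq:i.1}, even if they are required to be prime. Deshouillers \cite{De73} obtained a bound for $G^*(c)$ with the same leading term. Kumchev and Petrov \cite{KP19} showed that $s \ge 4c\log c+\frac43c+10$ primes are enough when $c>5$, and that these can be taken of the form $\lfloor m^{1/\gamma}\rfloor$ with $\gamma$ close to $1$. The asymptotic formulae for the two problems have been studied in \cite{AZ84,Po21,Bh26} and at present require about $c^2$ variables. As far as we know, every published bound for $G(c)$ or $G^*(c)$ that holds for all large non-integer $c$ has order at least $c\log c$.

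For integer exponents $k$, the order $k\log k$ goes back to Vinogradov, and it persisted through the work of Wooley \cite{Wo92} and of Br\"udern and Wooley \cite{BW23}. Chow and Dietmann \cite{CD26} have recently proved that $G(k)\ll k$; see also Davidson \cite{Da26}. Their argument rests on congruences to moduli $m^k$, which have no counterpart for a general real exponent. By a different method, we remove almost all of the logarithm in the non-integer case.

\begin{theorem}\label{thm1}
There are absolute constants $c_0$ and $C_0$ with the following property. If $c\ge c_0$, $c\notin\mathbb N$ and $s\ge C_0c(\log\log c)^2$, then for all sufficiently large real $N$ the inequality
\[ \big| x_1^c + x_2^c + \dots + x_s^c - N \big| < N^{-1/c^4} \]
has a solution in positive integers. In particular, $G(c)\ll c(\log\log c)^2$.
\end{theorem}

No Diophantine condition is imposed on $c$, and the number of variables is best possible up to a factor $O((\log\log c)^2)$. We have not been able to remove that factor. Also, the proof multiplies blocks of variables by common factors, so it does not improve the bounds for prime variables in \cite{PS52,KP19}. It does apply to \eqref{eq:i.2}.

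\begin{theorem}\label{thm2}
Under the hypotheses of Theorem \ref{thm1}, every sufficiently large integer is a sum of $s$ numbers $\lfloor x^c\rfloor$ with $x\in\mathbb N$. In particular, $G^*(c)\ll c(\log\log c)^2$.
\end{theorem}

The logarithm in the older bounds comes from diminishing ranges: $u$ variables produce a $1$-separated set $\mathcal S\subset[0,N]$ of about $N^{1-e^{-u/c}}$ sums. We stop at $u\asymp c\log\log c$. We then show that, for suitable integers $n_1,n_2$, the set $n_1^c\mathcal S+n_2^c\mathcal S$ has many well-separated points in a single unit interval (Corollary \ref{cor:sums}). This is false for integer $c$. Multiplication by $c$th powers moves these points to the scales that the remaining diminishing ranges would have covered.

If Corollary \ref{cor:sums} failed, the large spectrum of $\mathcal S$ would be nearly closed under addition and under multiplication by $c$th powers of rationals. Bourgain, Glibichuk and Konyagin \cite{BGK06} use the spectrum in a similar way in finite fields. We exclude this possibility in Lemma~\ref{lem:exp}, a discretized sum--product estimate in the spirit of Bourgain \cite{Bo03}. Its proof combines entropy inequalities with an auxiliary function, constructed as in transcendence theory, that yields a very small non-zero combination of the multipliers. The main step is Lemma \ref{lem:stage}, which improves the quality of the near-closure. It uses ideas of Petridis \cite{Pe12} and of Gowers, Green, Manners and Tao \cite{GGMT25}.

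\medskip

\paragraph*{\em Notation.}
From now on $c$ is a sufficiently large non-integer, $\ell=\log c$, and $N$ is sufficiently large in terms of $c$ and $s$. A \emph{power} is a number $x^c$ with $x\in\mathbb N$. Implied constants are absolute unless a subscript indicates otherwise. We write $e(x)=e^{2\pi ix}$ and $\widehat\lambda(\theta)=\int e(\theta v)\,d\lambda(v)$. Shannon entropy and mutual information, with natural logarithms, are denoted by $\bH$ and $\bI$.

\section{Lemmas}

A \emph{system} $V=(v,w)$ is a pair of jointly distributed random variables, each taking finitely many values, with $v$ real. We call $v$ its \emph{value} and $w$ its \emph{label}. A finitely supported probability measure is a system with a constant label. For scales $0<r\le r'$, put
\[ H_r(V)=\bH\big(\lfloor v/r\rfloor\mid w\big), \qquad H_{r,r'}(V)=H_r(V)-H_{r'}(V). \]
We write $H$ for $H_r$ when the scale is understood.

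Let $\lambda V=(\lambda v,w)$. A sum of systems is always formed from \emph{independent} copies, and its label lists all their labels. Thus $V+V$ is not $2V$. The sum of $n$ copies of $V$ is denoted by $V^{[n]}$. A \emph{refinement} of $V$ is a system $(v,(w,w'))$, and a \emph{part} of $V$ is a refinement of a summand of $V$. If $U$ is independent of $V$ and has value $u$, then $V\wedge U$ is the refinement of $V$ by the label of $U$ and by $\lfloor(u+v)/r\rfloor$. For a real $\gamma$ and a finitely supported positive measure $\pi$, put
\[ d_\gamma(V)=H(V+\gamma V)-H(V), \qquad d_\pi(V)=\int d_\gamma(V)\,d\pi(\gamma). \]
Finally, let $d^*(V)=\bH(\lfloor(v_1+v_2)/r\rfloor\mid w)-H(V)$, where $v_1,v_2$ are conditionally independent copies of $v$ with the \emph{same} label $w$.

We write $a\preceq b$ for $a\le b+C$, and $a\simeq b$ for $a\preceq b\preceq a$. Here $C$ may depend on the number of summands, on upper bounds for the dilation factors and for the mass of $\pi$, and on the parameters $t,t'$ below. It does not depend on the systems or the scales. In the application, $C$ is bounded in terms of $c$, while the relevant entropies tend to infinity with $N$. Changing the value of a system by $O(r)$ changes $H_{r'}$ by $O(1)$ for all $r'\ge r$, so we may round values freely.

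\begin{lemma}\label{lem:basic}
The following hold for all systems and all $r'\ge r$.
\begin{enumerate}
\item[(a)] One has $0\preceq H_{r,r'}(V)\preceq\log(r'/r)$. If $V$ is a part of $U$, then $H(V)\preceq H(U)$ and $H_{r,r'}(V)\preceq H_{r,r'}(U)$. Consequently, both
\[ H_{r'}(U+V)-H_{r'}(U) \quad\text{and}\quad H_{r,r'}(U+V)-H_{r,r'}(U) \]
are $\preceq H(U+V)-H(U)$, and $H(V)+\log|\gamma|\preceq H(\gamma V)\preceq H(V)$ for $0<|\gamma|\le1$.
\item[(b)] One has
\begin{gather*}
H(U+W+V)-H(U+W)\preceq H(U+V)-H(U)\preceq H(V),\\
H(U\pm V)\preceq H(U+W)+H(W+V)-H(W).
\end{gather*}
\item[(c)] If $B=\lambda_1U+\dots+\lambda_nU$ and $\lambda=\lambda_1+\dots+\lambda_n$, then
\[ H(B+\lambda V)-H(B)\preceq n\big(H(U+V)-H(U)\big). \]
\item[(d)] One has $H(U+V)+H(V\wedge U)\simeq H(U)+H(V)$. For $|\gamma|\le1$,
\[ H\big(U+V+\gamma(U'+V')\big)+H\big((V\wedge U)+\gamma(V'\wedge U')\big)\preceq H(U+\gamma U')+H(V+\gamma V'). \]
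\item[(e)] If $y,y'$ take values in $r\mathbb Z$ and $Y=(y,(w,y+y'))$, then
\[ d^*(Y)\le3\bI(y;y'\mid w)+2\bH(y+y'\mid w)-\bH(y\mid w)-\bH(y'\mid w). \]
\end{enumerate}
\end{lemma}

\begin{proof}
We condition on all labels throughout. For (a), note that
\[ H_{r,r'}(V)\simeq\bH\big(\lfloor v/r\rfloor\mid\lfloor v/r'\rfloor\big) \quad\text{and}\quad H(\gamma V)\simeq H_{r/|\gamma|}(V). \]
Conditioning reduces entropy, and conditioning a sum on one summand leaves a translate of the other. After rounding, (b) consists of the standard submodularity and triangle inequalities for sums of independent variables; see \cite{Ta10} or \cite[Appendix A]{GGMT25}.

For (c), let $u_1,\dots,u_n$ be the values of the copies of $U$, and put $y_i=\lfloor(u_i+v)/r\rfloor$. The $y_i$ determine $\sum\lambda_i(u_i+v)$ to within a bounded multiple of $r$, and they are conditionally independent given $v$. Hence
\[ H(B+\lambda V)-H(B)\preceq\bI(v;y_1,\dots,y_n)\le\sum_i\bI(v;y_i)\simeq n\big(H(U+V)-H(U)\big). \]

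The first assertion of (d) is the chain rule. In the second, the right side is the joint entropy at scale $r$ of $u+\gamma u'$ and $v+\gamma v'$. This equals the entropy of their sum plus the entropy of $v+\gamma v'$ given that sum. The sum is determined to within $O(r)$ by the rounded values of $u+v$ and $u'+v'$, and the assertion follows. It is a case of the fibring inequality of \cite{GGMT25}.

Part (e) is the entropic Balog--Szemer\'edi--Gowers lemma \cite[Lemma A.2]{GGMT25}. Indeed, once $y+y'$ is fixed, the Ruzsa distance between $y$ and $y'$ is $\bH(y_1+y_2)-\bH(y)$, where $y_1,y_2$ are independent copies of $y$.
\end{proof}

The next lemma adapts the minimization in Petridis' proof \cite{Pe12} of Pl\"unnecke's inequality. It controls ratios of entropies rather than their differences.

\begin{lemma}\label{lem:pet}
Let $\pi$ be a finitely supported positive measure on $[-1,1]$, let $0<t<t'\le1$, and suppose that $d_\pi(V_0)\le tH(V_0)$. Then $V_0$ has a refinement $V$ with $H(V)\succeq(1-t/t')H(V_0)$ such that
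\[ d_\pi(P)\preceq t'H(P) \]
for every system $P=\lambda_1V+\dots+\lambda_nV$, at scale $r$ and at every larger scale.
\end{lemma}

\begin{proof}
Put $\Phi_r=d_\pi-t'H$, computed at scale $r$. Choose $V$ so that $\Phi_r(V)$ is within $1$ of the infimum of $\Phi_r$ over the refinements of $V_0$. Then
\[ -t'H(V)\preceq\Phi_r(V)\preceq-(t'-t)H(V_0), \]
which gives the lower bound for $H(V)$. For every $U$, Lemma \ref{lem:basic}(d) gives
\[ \Phi_r(U+V)+\Phi_r(V\wedge U)\preceq\Phi_r(U)+\Phi_r(V). \]
Since $V\wedge U$ is a refinement of $V_0$, we obtain
\begin{equation}\label{eq:pet}
\Phi_r(U+V)\preceq\Phi_r(U).
\end{equation}

Let $r'\ge r$, and let $W$ be uniform on $r\mathbb Z\cap[0,r']$. By Lemma \ref{lem:basic}(a), for all $U$ and $|\gamma|\le1$,
\[ H_r(U+W)\simeq H_r(U+W+\gamma W)\simeq H_{r'}(U)+\log(r'/r). \]
Thus $\Phi_r(U+W)\simeq\Phi_{r'}(U)-t'\log(r'/r)$, and \eqref{eq:pet} holds at every scale $r'\ge r$. It also holds at scales smaller than $r$ by a bounded factor. Applying it to $\lambda^{-1}U$ at scale $r'/|\lambda|$, we get $\Phi_{r'}(U+\lambda V)\preceq\Phi_{r'}(U)$. Induction on $n$ now gives $\Phi_{r'}(P)\preceq0$.
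\end{proof}

Let $\pi,\pi'$ be finitely supported probability measures on $[e^{-E},1]$. We call $(\pi,\pi')$ an \emph{$(E,\vartheta)$-pair} if, for each $\xi$ in the support of $\pi'$, the image of $\pi$ under $\gamma\mapsto\xi\gamma$ differs from $\pi$ by a measure of total variation at most $\vartheta$. The following lemma is a relative of the theorem of Schlichting \cite{Sc80} and Bergman and Lenstra \cite{BL89}, which finds an invariant subgroup close to an almost invariant one.

\begin{lemma}\label{lem:inv}
Let $(\pi,\pi')$ be an $(E,\vartheta)$-pair, let $Y$ be a system with values in $[-B,B]$, where $B\ge r$, and put $D=d_\pi(Y)+E$. There is a system $Z$ with values in $[-B,B]$ such that
\begin{gather*}
d_{\pi'}(Z)\preceq D/100+2000\big(d^*(Y)+E+\vartheta H(Y)\big),\\
|H(Z)-H(Y)|\preceq5D,\qquad H_{r,r'}(Z)\preceq H_{r,r'}(Y)+5D\quad(r'\ge r).
\end{gather*}
\end{lemma}

\begin{proof}
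For $0\le\mu\le1$, put
\[ \Psi_\mu(Z)=\int H(Z+\gamma Y)\,d\pi(\gamma)-\mu H(Z)-(1-\mu)H(Y), \]
and let $\psi(\mu)$ be the infimum of $\Psi_\mu$ over all systems. Then $\psi$ is concave, and $-E\preceq\psi(\mu)\le\Psi_\mu(Y)=d_\pi(Y)$. Its slopes on $[1/4,3/4]$ therefore have absolute value $\preceq4D$. Let $\nu=1/2000$. Among the $999$ multiples $\mu$ of $\nu$ in $(1/4,3/4)$, there is one with
\begin{equation}\label{eq:second}
2\psi(\mu)-\psi(\mu+\nu)-\psi(\mu-\nu)\preceq\nu D/100.
\end{equation}

Choose $Z=(z,w)$ with $\Psi_\mu(Z)\simeq\psi(\mu)$. Refining $Z$ by $\lfloor z/B\rfloor$ lowers both $H(Z)$ and $H(Z+\gamma Y)$ by $H_B(Z)+O(1)$, so it preserves this property. We make this refinement and subtract $B\lfloor z/B\rfloor$ from $z$. The values of $Z$ then lie in $[0,B]$. Since $\Psi_\mu(Z)\preceq d_\pi(Y)$, we have
\[ \int\big(H(Z+\gamma Y)-H(Z)\big)\,d\pi\preceq4D,\qquad\int\big(H(Z+\gamma Y)-H(\gamma Y)\big)\,d\pi\preceq4D. \]
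The last two assertions of the lemma follow from this and Lemma \ref{lem:basic}(a).

Let $\xi$ lie in the support of $\pi'$. As $0\preceq H(\xi Z+\gamma Y)-H(\xi Z)\preceq H(Y)$, we may replace $\gamma$ by $\xi\gamma$ in $\Psi_\mu(\xi Z)$ at a cost of $\vartheta H(Y)$. Hence
\[ \Psi_\mu(\xi Z)\preceq\psi(\mu)+E+\vartheta H(Y). \]
Put $Z^+=Z+\xi Z$ and $Z^-=(\xi Z)\wedge Z$. Let $Y_0$ be the law of the value of $Y$ conditioned on one value of its label. Lemma \ref{lem:basic}(d) gives
\[ H(Z^++\gamma Y_0)+H\big(Z^-+\gamma(Y_0\wedge Y_0)\big)\preceq H(Z+\gamma Y_0)+H(\xi Z+\gamma Y_0). \]
By the data processing inequality, replacing $Y_0\wedge Y_0$ by $Y_0$ increases the second term by at most $d_1(Y_0)+O(1)$. Averaging over $Y_0$ and $\gamma$, we find that
\[ \Psi_\mu(Z^+)+\Psi_\mu(Z^-)\preceq2\psi(\mu)+d^*(Y)+E+\vartheta H(Y). \]
On the other hand, $\Psi_\mu(Z^\pm)\ge\psi(\mu\pm\nu)\pm\nu(H(Z^\pm)-H(Y))$, and $H(Z^+)-H(Z^-)\succeq d_\xi(Z)$. With \eqref{eq:second}, this gives the required bound for each $d_\xi(Z)$.
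\end{proof}

We now show that a small ratio $d_\pi/H$ can always be reduced. Condition \eqref{eq:hyp} also records that there is little entropy at the scales just above $r$.

\begin{lemma}\label{lem:stage}
There are absolute constants $\eta,t_1\in(0,1/10)$ and $K\ge2$ with the following property. Let $0<t\le t_1$, $\Delta>0$, and let $V_0$ be a system with values in $[-B,B]$, where $B\ge re^\Delta$. Suppose that $h=H_r(V_0)$ is sufficiently large in terms of $t$, that $(\pi,\pi')$ is an $(E,t^2)$-pair with $E\le t^2h$, and that
\begin{equation}\label{eq:hyp}
d_\pi(V_0)\le th,\qquad H_{r,re^\Delta}(V_0)\le\eta^2h.
\end{equation}
Then there are a system $Z$ with values $O_t(B)$, an interval $[r',r'e^{\Delta/K}]\subset[r,re^\Delta]$ and a measure $\pi''\in\{\pi,\pi'\}$ such that, at scale $r'$,
\[ h/K\le H(Z)\le Kh,\qquad d_{\pi''}(Z)\le(1-\eta)tH(Z),\qquad H_{r',r'e^{\Delta/K}}(Z)\le\eta^2H(Z). \]
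\end{lemma}

\begin{proof}
Let $m$ be a large power of $2$, and let $\eta$ be small in terms of $m$. Choose $K_1\ge 1$ so that $K_2=(7mK_1)^m$ satisfies $e^{K_1/2}>3K_2/\eta$, and put $K=\lceil2^{m+3}\eta^{-5}K_2\rceil$. Finally, let $t_1$ be small in terms of all these.

\smallskip

{\sl Step 1: A system that absorbs small integer dilations.} Let $V$ be given by Lemma \ref{lem:pet} with $t'=(1+\eta)t$. By \eqref{eq:hyp} and Lemma \ref{lem:basic}(a), we have $H_{re^\Delta}(V)\ge2\eta h/3$. Let $P$ be a sum of $O_t(1)$ dilates of $V$ by factors $O_t(1)$, one of them $V$ itself. For $2\le j\le m$ and $\gamma$ in the support of $\pi$, parts (b) and (c) of Lemma \ref{lem:basic} give
\begin{align*}
H\big(P+(\gamma P)^{[j]}+jP\big)&\preceq H\big(P+(\gamma P)^{[j]}\big)+j\big(d_\gamma(P)+E\big)\\
&\preceq H(P)+2jd_\gamma(P)+jE.
\end{align*}
Averaging over $\gamma$, we get $d_j(P)\le3jtH(P)$. Then Lemma \ref{lem:basic}(b) gives, for $R=O_t(1)$,
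\[ H(P+jP+\dots+j^RP)\preceq H(P)+Rd_j(P)\le(1+3mRt)H(P). \]
Apply this for $j=2,\dots,m$ in turn. With $R_0=\lceil K_1/t\rceil$, the systems
\[ P_R=\sum_{0\le l_2,\dots,l_m\le R}2^{l_2}3^{l_3}\cdots m^{l_m}V \]
then satisfy $H_r(P_R)\le K_2h$ for $R\le R_0$.

Divide $[r,re^\Delta]$ into $K$ intervals of equal logarithmic length. For one of them, say $[r',r'e^{\Delta/K}]$, the functional $H'=H_{r',r'e^{\Delta/K}}$ satisfies $H'(P_{R_0})\le\eta^5h$. From now on we work at scale $r'$. We have $\eta h/2\le H(P_R)\preceq K_2h$ for $R\le R_0$, and $(1+t)^{R_0}\ge e^{K_1/2}$. So $H(P_{R+1})\le(1+t)H(P_R)$ for some $R<R_0$. Put
\[ P=P_R,\qquad P^+=P_{R+1},\qquad h_1=H(P),\qquad D=th_1. \]
Note that $jP$ is a summand of $P^+$ for $1\le j\le m$, and that $E\le\eta D$.

Let $\gamma_1,\dots,\gamma_m$ be independent with law $\pi$, and let $\E$ denote the mean over them. For $\omega\in\{0,1\}^j$, write $\gamma_\omega=\gamma_1^{\omega_1}\cdots\gamma_j^{\omega_j}$. For each choice of the $\gamma_l$, define
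\[ S^+=\sum_{\omega\in\{0,1\}^m}\gamma_\omega P^+. \]
Each operation $U\mapsto U+\gamma_lU$ multiplies the mean entropy by at most $1+t'$, by Lemma \ref{lem:pet}. Hence, using Lemma \ref{lem:basic}(a) for the last bound,
\begin{equation}\label{eq:Splus}
\begin{gathered}
\E H(S^+)\le h_1+(m+2)D,\qquad\E\big(H(S^+)+d_\pi(S^+)\big)\le h_1+(m+3)D,\\
\E H'(S^+)\le3\eta^4h_1.
\end{gathered}
\end{equation}

It suffices to find $\pi''\in\{\pi,\pi'\}$ and systems $Z$, depending on the $\gamma_l$, with values $O_t(B)$, with $H(Z)\le Kh$, and with
\begin{equation}\label{eq:goal}
\E H(Z)\ge(1-\eta^2)h_1,\qquad\E H'(Z)\le4\eta^4h_1,\qquad\E d_{\pi''}(Z)\le(1-3\eta)D.
\end{equation}
Indeed, for some choice of the $\gamma_l$ we then have
\[ (1-\eta)H(Z)-t^{-1}d_{\pi''}(Z)-\eta^{-2}H'(Z)\ge\eta h_1. \]
Since $d_{\pi''}\succeq0$ and $H'\succeq0$, this implies the lemma.

\smallskip

{\sl Step 2: Sums that are nearly independent.} For $0\le j\le m$ in the first case and $0\le j<m$ in the second, put
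\[ S_j=\sum_{\omega\in\{0,1\}^j}\gamma_\omega P,\qquad T_j=\sum_{\omega\in\{0,1\}^j}\gamma_\omega\big((\gamma_mP)\wedge P\big). \]
These are parts of $S^+$, and Lemma \ref{lem:basic}(d) gives $\E H(T_0)\succeq h_1-(1+2\eta)D$. So they meet all the requirements on $Z$, except possibly the last one in \eqref{eq:goal}. We may therefore assume that $\E d_\pi(S_j)$ and $\E d_\pi(T_j)$ always exceed $(1-3\eta)D$. With Lemma \ref{lem:pet}, this gives
\begin{equation}\label{eq:ST}
\E H(S_j)=h_1+jD+O(\eta mD),\qquad\E H(T_{m-1})\ge h_1+(m-2)D-O(\eta mD).
\end{equation}

For $\omega\in\{0,1\}^m$, let $p_\omega$ be the values of independent copies of $P$, and let $w$ list their labels. Put
\[ q_\omega=r'\lfloor\gamma_\omega p_\omega/r'\rfloor,\qquad z=\sum_\omega q_\omega,\qquad z_l=\sum_{\omega:\,\omega_l=1}q_\omega\quad(1\le l\le m). \]
Let $\bH^*$ and $\bI^*$ denote entropy and information conditioned on $\gamma_1,\dots,\gamma_m,w,z$. They are unchanged when the $z_l$ are permuted. Given the $\gamma_l$ and $w$, the variables $z_m$ and $z-z_m$ are independent. Hence \eqref{eq:ST} gives
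\[ \bH^*(z_m)\preceq2\E H(S_{m-1})-\E H(S_m)\le h_1+(m-2)D+O(\eta mD). \]
The integers $\lfloor(p_{\omega0}+\gamma_mp_{\omega1})/r'\rfloor$, $\omega\in\{0,1\}^{m-1}$, determine $z,z_1,\dots,z_{m-1}$ to within $O_m(r')$. When $z_m$ is labelled by them and by $w$, it becomes $T_{m-1}$, up to rounding. Therefore
\begin{equation}\label{eq:zlow}
\bH^*(z_m\mid z_1,\dots,z_{m-1})\ge h_1+(m-2)D-O(\eta mD).
\end{equation}
It follows that $\bI^*(z_m;z_1,\dots,z_{m-1})\ll\eta mD$. Put $y_n=z_1+\dots+z_n$. By the chain rule and symmetry,
\begin{equation}\label{eq:indep}
\bI^*(y_n;y_{2n}-y_n)\ll\eta m^2D\qquad(n\le m/2).
\end{equation}

\smallskip

{\sl Step 3: Conclusion.} Up to rounding, $y_n$ is $\sum_\omega(\omega_1+\dots+\omega_n)\gamma_\omega p_\omega$, which is the value of a summand of $S^+$. So \eqref{eq:Splus} and \eqref{eq:zlow} give
\[ h_1+(m-3)D\le\bH^*(y_n)\preceq h_1+(m+2)D\qquad(1\le n\le m). \]
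For some $n\in\{1,2,4,\dots,m/2\}$, we thus have $\bH^*(y_{2n})-\bH^*(y_n)\preceq5D/\log_2m$. Let $Y=(y_n,(w,z,y_{2n}))$. By \eqref{eq:indep} and Lemma \ref{lem:basic}(e),
\[ \E d^*(Y)\ll D/\log m+\eta m^2D. \]
Also,
\[ \E H(Y)=2\bH^*(y_n)-\bI^*(y_n;y_{2n}-y_n)-\bH^*(y_{2n})\ge h_1+(m-4)D. \]
Up to rounding, $Y$ is a part of $S^+$, and $Y+\gamma Y$ is a part of $S^++\gamma S^+$. So \eqref{eq:Splus} yields $\E d_\pi(Y)\preceq7D$ and $\E H'(Y)\preceq3\eta^4h_1$.

Apply Lemma \ref{lem:inv} to each $Y$. The resulting systems $Z$ satisfy
\[ \E d_{\pi'}(Z)\le D/10+O\big(D/\log m+\eta m^2D\big)\le D/2. \]
They also satisfy the first two conditions in \eqref{eq:goal}, since $t$ is small. Finally, $H(Z)\preceq6H(Y)+5E$ and $H(Y)\preceq2^mK_2h$, so $H(Z)\le Kh$.
\end{proof}

Next we relate entropy to two-point measures, following Varj\'u \cite{Va19}; see also Hochman \cite{Ho14}. For a system $V=(v,w)$, put
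\[ f_r(x)=r^{-1}\Pr(x-r<v\le x\mid w),\qquad o_r(V)=\E\int\min\big(f_r(x),f_r(x-r)\big)\,dx, \]
where the mean is over $w$. We say that $V$ \emph{splits in an interval $\mathcal J$ with probability $p$} if it can be realized with $v=v'+by$, where $b$ is uniform on $\{0,1\}$ and independent of $(v',y,w)$, and $\Pr(y\in\mathcal J)\ge p$. In that case $V+U$ splits in $\mathcal J$, and $\lambda V$ splits in $|\lambda|\mathcal J$, with probability $p$. Moreover, $V^{[n]}$ splits in $\mathcal J$ with probability $1-(1-p)^n$.

\begin{lemma}\label{lem:split}
Let $a<a'$ be integers.
\begin{enumerate}
\item[(a)] One has $H_{2^a,2^{a'}}(V)\succeq(\log2)\sum_{a\le i<a'}o_{2^i}(V)$.
\item[(b)] If $V$ splits in $[r/4,r]$ with probability $p$, then $o_r(V)\ge p/8$.
\item[(c)] Let $0<\rho<1$. Let $\Omega$ be the set of integers $i\in[a-\log_2(4/\rho),a')$ such that $V$ splits in $[2^i,2^{i+1}]$ with probability $\rho^2/16$. Then
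\[ H_{2^a,2^{a'}}(V)\preceq2\sqrt\rho\,(a'-a)+|\Omega|\log(8/\rho). \]
\end{enumerate}
\end{lemma}

\begin{proof}
The quantity $L_r=-\E\int f_r\log(rf_r)$ is the mean conditional entropy of $v$ over all translates of the partition into intervals of length $r$. So $L_r\simeq H_r(V)$. Since $2f_{2r}(x)=f_r(x)+f_r(x-r)$, we have
\[ L_r-L_{2r}=\E\int f_{2r}(x)\,\mathsf h\left(\frac{\min(f_r(x),f_r(x-r))}{2f_{2r}(x)}\right)dx, \]
where $\mathsf h$ is the binary entropy function. For $0\le p\le1/2$ one has $2p\log2\le\mathsf h(p)\le\min(\log2,2\sqrt p)$. Hence
\begin{equation}\label{eq:slope}
o_r(V)\log2\le L_r-L_{2r}\le\min\big(\log2,\,2o_r(V)^{1/2}\big).
\end{equation}
This proves (a). Part (b) holds because $o_r$ is concave in the law of $v$, and a uniform measure on two points at distance $y\le r$ has $o_r\ge y/(2r)$.

For (c), suppose that $o_r(V)\ge\rho$. Given the label, choose $x$ according to the density $\min(f_r(x),f_r(x-r))$. Then choose $v_0$ and $v_1$ according to the law of $v$ conditioned on $(x-2r,x-r]$ and $(x-r,x]$, respectively. This gives a measure of total mass $o_r(V)$ on triples $(w,v_0,v_1)$ with $0<v_1-v_0<2r$. The marginals $(v_0,w)$ and $(v_1,w)$ are dominated by the law of $(v,w)$, and hence so is their mean. The event $v_1-(x-r)\le\rho r/2$ has mass at most $\rho/2$. So for some $i$ with $\rho r/4\le2^i\le r$, the system $V$ splits in $[2^i,2^{i+1}]$ with probability $\rho/(2\log_2(8/\rho))\ge\rho^2/16$. Thus at most $|\Omega|\log_2(8/\rho)$ of the scales $2^a,\dots,2^{a'-1}$ have $o_r(V)\ge\rho$, and (c) follows from \eqref{eq:slope}.
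\end{proof}

The hypothesis $c\notin\mathbb N$ enters the sum--product argument through the following lemma.

\begin{lemma}\label{lem:aux}
There are an integer $k\asymp\ell$ and coefficients $e_\omega\in\{0,\pm1\}$ such that
\[ \Pi(z)=\sum_{\omega\in\{0,1\}^k}e_\omega\prod_{i=1}^k(1-iz)^{c\omega_i} \]
has a zero of finite order $J\ge c^4$ at $z=0$.
\end{lemma}

\begin{proof}
Put $J_0=\lceil c^4\rceil$, $k=\lceil4\log_2J_0\rceil$ and $F_\omega(z)=\prod_i(1-iz)^{\omega_i}$. Since $F_\omega^c=\sum_n\binom cn(F_\omega-1)^n$, the order is at least $J_0$ if the coefficient of $z^j$ in $\sum_\omega e_\omega(F_\omega-1)^n$ vanishes for $0\le j,n<J_0$. These are $J_0^2$ linear forms in the $e_\omega$, with integer coefficients of size at most $((k+1)!)^{J_0}$. On the $2^{2^k}\ge2^{J_0^4}$ vectors with entries $0$ and $1$, they take only $\exp(O(J_0^3k\log k))$ sets of values. So they have a common non-zero solution with entries $0,\pm1$.

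Continuation around $z=1/i$ multiplies $F_\omega^c$ by $e(c\omega_i)$, and $e(c)\ne1$. The functions $F_\omega^c$ thus have distinct monodromy characters and are linearly independent. Hence $\Pi$ is not identically zero.
\end{proof}

\begin{lemma}\label{lem:exp}
There are absolute constants $t_0>0$ and $A\ge1$ with the following property. Put
\[ Q=N^{\ell^{-A}},\qquad\Gamma=\big\{(n_1/n_2)^c:n_1,n_2\in\mathbb N,\ n_1\le n_2\le Q^{1/c^2}\big\}. \]
Let $\Theta\subset[-Q,Q]$ be $N^{-1}$-separated, with $|\Theta|\ge Q^{1/2}$ and with at most $Q^{t_0}$ points in any unit interval. Then, for some $\gamma\in\Gamma$, the set $\Theta+\gamma\Theta$ cannot be covered by $|\Theta|^{1+t_0}$ intervals of length $N^{-1}$.
\end{lemma}

\begin{proof}
Take $\eta,t_1,K$ from Lemma \ref{lem:stage}, and put $t_0=\min(t_1,\eta^2)/3$. Let $I$ be the least integer with $(1-\eta)^It_1\le\ell^{-6}$. Then $I\ll\log\ell$, so $K^I\le\ell^{A_1}$ for an absolute constant $A_1$. Put $A=2A_1+1$ and $\Delta=K^{-I}\log N$. Suppose that the conclusion fails.

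\smallskip

{\sl Step 1: The multipliers.} Let $k,J,\Pi$ be as in Lemma \ref{lem:aux}. Put
\[ \beta=(1-1/\lceil2c\rceil)^c,\qquad g_0=\lceil c^{-4}\log Q\rceil,\qquad L=g_0\log(1/\beta), \]
and note that $1/3\le\log(1/\beta)\le1$. Let $j_0$ be the largest integer with $2^{j_0}L\le\Delta/2$, so that $1\le j_0\ll\ell$. For $1\le i\le k$ and $0\le j<j_0$, put
\[ x_j=\lceil\exp(2^jL/J)\rceil,\qquad\xi_{ij}=(1-i/x_j)^c,\qquad\zeta_j=\Pi(1/x_j). \]
Then
\begin{equation}\label{eq:zeta}
\log|\zeta_j|=-2^jL+O_c(1).
\end{equation}

Let $M=\lceil\ell^{15}\rceil$, so that $2M^{I+1}\le c$. For $0\le\nu\le I+1$, let $\pi_\nu$ be the law of $\beta^g\prod_{i,j}\xi_{ij}^{l_{ij}}$, where the exponents are independent uniform integers with $0\le g<g_0M^\nu$ and $0\le l_{ij}<2M^\nu$. Each such product is $(n_1/n_2)^c$ with
\[ \log n_2\ll c^{-3}\ell\log Q+kcJ^{-1}\log N\ll c^{-3}\ell^{A+1}\log Q. \]
So it lies in $\Gamma$. Put $E=c^{-3}\log Q$. For $\nu'<\nu$, the pair $(\pi_\nu,\pi_{\nu'})$ is an $(E,\ell^{-12})$-pair, because $2(kj_0+1)/M\le\ell^{-12}$.

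\smallskip

{\sl Step 2: Iteration.} The uniform measure on $\Theta$ has entropy between $\frac12\log Q$ and $2\log Q$ at scale $N^{-1}$. It satisfies \eqref{eq:hyp} with $t=t_1$, $\pi=\pi_{I+1}$ and the interval of scales $[N^{-1},1]$. Apply Lemma \ref{lem:stage} $I$ times, lowering the index of $\pi$ by at most one each time. We obtain a system $V_0$ with values $O_c(Q)$, a scale $r\in[N^{-1},e^{-\Delta}]$ and an index $\nu\ge1$ such that, at scale $r$ and with $h=H(V_0)$,
\[ \tfrac12\ell^{-A_1}\log Q\le h\le2\ell^{A_1}\log Q,\qquad d_{\pi_\nu}(V_0)\le\ell^{-6}h,\qquad H_{r,re^\Delta}(V_0)\le\eta^2h. \]

Let $\xi$ and $\gamma$ lie in the supports of $\pi_0$ and $\pi_\nu$. Lemma \ref{lem:basic}(b) with $W=\gamma\xi V_0$ gives $d_\xi(V_0)\preceq d_{\gamma\xi}(V_0)+d_\gamma(V_0)+2E$. Averaging over $\gamma$, we get $d_\xi(V_0)\le3\ell^{-6}h$. Lemma \ref{lem:basic}(b) also gives $d_{-1}\preceq2d_1$.

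From now on $g$ is a uniform integer in $[0,g_0)$. Let $\pi$ be the sum of the law of $\beta^g$ and of unit masses at $1$, $-1$ and all the $\xi_{ij}$. Then $d_\pi(V_0)\ll\ell^{-4}h$. By Lemma \ref{lem:pet}, there are $t'\asymp\ell^{-4}$ and a refinement $V$ of $V_0$ with $H(V)\succeq h/2$ such that
\begin{equation}\label{eq:final}
\E d_{\beta^g}(V)\preceq t'h,\qquad H(P+\gamma P)\preceq(1+t')H(P)\quad(\gamma=\pm1,\ \xi_{ij}),
\end{equation}
for every sum $P$ of $O_c(1)$ dilates of $V$ by factors in $[-1,1]$.

\smallskip

{\sl Step 3: Multiplication by $\zeta_j$.} Let $U=V^{[4^k]}$. By \eqref{eq:final}, $H(U)\preceq(1+t')^{2k}h\le2h$. By Lemma \ref{lem:basic}(b), the increments of $n\mapsto H(V^{[n]})$ are non-increasing up to bounded errors. So $H(U+V)-H(U)\preceq2h/4^k$. Fix $j$, and put
\[ \xi_\omega=\prod_i\xi_{ij}^{\omega_i},\qquad B=\sum_\omega e_\omega\xi_\omega U,\qquad B'=\sum_\omega(\xi_\omega U-\xi_\omega U). \]
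Both $B$ and $V$ are summands of $B'$, and $H(B')\preceq(1+t')^{3k+1}H(V)$ by \eqref{eq:final}. Since $\zeta_j=\sum_\omega e_\omega\xi_\omega$, parts (b) and (c) of Lemma \ref{lem:basic} give
\[ H(V+\zeta_jV)\preceq H(B'+\zeta_jV)\preceq H(B')+2^{1-k}h\le H(V)+O(\ell^{-3}h). \]

For $0<|\lambda|,|\lambda'|\le1$, parts (a) and (b) of Lemma \ref{lem:basic}, with $W=\lambda V$, give $d_{\lambda\lambda'}(V)\preceq d_\lambda(V)+d_{\lambda'}(V)$. Consider the random multiplier $\lambda=\beta^g\prod_j\zeta_j^{b_j}$, with independent $b_j$ uniform on $\{0,1\}$. We have shown that
\begin{equation}\label{eq:lambda}
\E d_\lambda(V)\ll\ell^{-2}h.
\end{equation}
By \eqref{eq:zeta},
\[ -\log|\lambda|=g\log(1/\beta)+L\sum_jb_j2^j+O_c(1), \]
where the error does not depend on $g$. Hence $-\log|\lambda|\le\Delta/2+O_c(1)$, and $\log|\lambda|$ lies in any given unit interval with probability $O(1/\Delta)$.

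\smallskip

{\sl Step 4: The contradiction.} Let $a=\lfloor\log_2(re^\Delta)\rfloor$ and $a'=\lceil\log_2Q\rceil$. Then $a'-a\le2\log N$ and $H_{2^a,2^{a'}}(V)\ge h/3$. Lemma \ref{lem:split}(c) with $\rho=\ell^{-4A}$ gives a set $\Omega$ of size $\gg h/\log\ell$. We shrink it so that $|\Omega|=\lceil\ell^{-1/2}h\rceil$.

Let $n$ be the least power of $2$ exceeding $16\rho^{-2}$, and put $V'=V^{[n]}$. Then $V'$ splits in $[2^i,2^{i+1}]$ with probability $1/2$ for each $i\in\Omega$. By \eqref{eq:final}, $H(V')\le H(V)+\ell^{-3}h$. Parts (a) and (b) of Lemma \ref{lem:basic} then give $d_\lambda(V')\preceq d_\lambda(V)+2\ell^{-3}h$.

Take $q=\lceil\ell\rceil$ independent copies $\lambda_1,\dots,\lambda_q$ of $\lambda$, and put $W=V'+\lambda_1V'+\dots+\lambda_qV'$. By Lemma \ref{lem:basic}(b) and \eqref{eq:lambda},
\[ \E H(W)\preceq H(V')+q\,\E d_\lambda(V')\le2h. \]
On the other hand, Lemma \ref{lem:split}(b) gives $o_{2^i}(W)\ge1/16$ for each $i$ in
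\[ \Omega'=\bigcup_{l\le q}\big(\Omega+1+\lceil\log_2|\lambda_l|\rceil\big). \]
All these $i$ have $2^i\ge r$, so $H(W)\succeq|\Omega'|/32$ by Lemma \ref{lem:split}(a). Since $q|\Omega|/\Delta\ll\ell^{-1/2}$, inclusion--exclusion gives
\[ \E|\Omega'|\ge q|\Omega|-O\big(q^2|\Omega|^2/\Delta\big)\gg\ell^{1/2}h. \]
For large $c$, this contradicts the upper bound for $\E H(W)$.
\end{proof}

We now return to sums of powers. For a finitely supported probability measure $\lambda$, put
\[ \mathcal I(\lambda,r)=\int_{-1/r}^{1/r}\big|\widehat\lambda(\theta)\big|^2\,d\theta. \]

\begin{lemma}\label{lem:ms}
If $v,v'$ are independent with law $\lambda$, then $\mathcal I(\lambda,r)\asymp r^{-1}\Pr(|v-v'|\le r)$. The upper bound remains true when coefficients of modulus at most $1$ are inserted in the sum $\widehat\lambda(\theta)$. In particular, $\mathcal I(\lambda,r/T)\ll T\mathcal I(\lambda,r)$ for $T\ge1$.
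\end{lemma}

\begin{proof}
This is standard. For the upper bound, majorize the indicator of $[-1/r,1/r]$ by a multiple of a Fej\'er kernel whose Fourier transform is supported in $[-r,r]$. For the lower bound, minorize it by $\max(0,1-r|\theta|)$. This gives $\mathcal I(\lambda,r)\gg r^{-1}\Pr(|v-v'|\le r/2)$, and Cauchy's inequality over intervals of length $r/2$ completes the proof.
\end{proof}

\begin{corollary}\label{cor:sums}
There is an absolute constant $\kappa>0$ with the following property. Let $Q$ be as in Lemma \ref{lem:exp}, and put $u=\lceil(A+1)c\log\ell\rceil$. Then some unit interval in $[0,NQ]$ contains a $Q^{-1}$-separated set of at least $Q^\kappa$ sums of $2u$ powers.
\end{corollary}

\begin{proof}
First, for each $j\ge0$ there is a $1$-separated subset of $[0,N]$ consisting of $\gg_{c,j}N^{1-(1-1/c)^j}$ sums of $j$ powers. This follows by induction. With $X=(N/2)^{1/c}$, add the powers $x^c$, $X/2<x\le X$, to the set for $j-1$ and $(X/2)^{c-1}$. Let $\mathcal S$ be this set for $j=u$, so that $|\mathcal S|\ge NQ^{-\kappa}$.

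Suppose that the corollary fails. We write $\lessapprox$ for inequalities that hold up to a factor $Q^{O(\kappa)}$. If $\gamma=(n_1/n_2)^c\in\Gamma$, then $n_2^c\le Q^\kappa$, and $n_2^c(\mathcal S+\gamma\mathcal S)$ consists of sums of $2u$ powers. Hence
\begin{equation}\label{eq:cover}
\mathcal S+\gamma\mathcal S\text{ is covered by }O(NQ^{2\kappa})\text{ intervals of length }Q^{-1}.
\end{equation}

Let $f(\theta)=|\mathcal S|^{-1}\sum_{a\in\mathcal S}e(a\theta)$ and $\alpha=Q^{-2\kappa}$. By Lemma \ref{lem:ms}, the integrals of $|f|^2$ and $N^{-2}|f'|^2$ over any unit interval are $O(Q^\kappa/N)$. By the same lemma and \eqref{eq:cover} with $\gamma=1$,
\[ \int_{-Q}^Q|f(\theta)|^4\,d\theta\gg Q^{1-2\kappa}/N. \]
The points with $|f|<\alpha$ contribute $O(Q^{1-3\kappa}/N)$. So there is an $N^{-1}$-separated set $\Theta_0\subset[-Q,Q]$, of size $\gg Q^{1-2\kappa}$, on which $|f|\ge\alpha$. The Sobolev--Gallagher inequality
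\[ |f(\theta)|^2\le\int_\theta^{\theta+1/N}\big(N|f|^2+2|ff'|\big) \]
shows that $\Theta_0$ has $O(Q^{5\kappa})$ points in any unit interval.

We claim that, for every non-empty $\Theta\subset\Theta_0$ and every $\gamma\in\Gamma$,
\begin{equation}\label{eq:energy}
\#\big\{\theta_1,\dots,\theta_4\in\Theta:|\theta_1-\theta_2-\gamma(\theta_3-\theta_4)|\le N^{-1}\big\}\gtrapprox|\Theta|^4/Q.
\end{equation}
To see this, put
\[ F(z)=\frac1{|\Theta|}\sum_{\theta\in\Theta}\frac{|f(\theta)|}{f(\theta)}\,e(\theta z). \]
Then $|F|\le1$, $F'\ll Q$, and the mean of $F$ over $\mathcal S$ is at least $\alpha$. So there are $\mathcal S'\subset\mathcal S$ with $|\mathcal S'|\gtrapprox N$ and $\rho\asymp\alpha/Q$ such that $|F|\ge\alpha/4$ within distance $2\rho$ of $\mathcal S'$. By \eqref{eq:cover}, for some $x$ there are $\gtrapprox N$ pairs $a,a'\in\mathcal S'$ with $|a'+\gamma a-x|\le\rho$. Different pairs have different $a$. Integrating over the $\rho$-neighbourhoods of these $a$, we get
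\[ \int_{-2N}^{2N}|F(z)F(x-\gamma z)|^2\,dz\gtrapprox N/Q. \]
Now \eqref{eq:energy} follows from Lemma \ref{lem:ms}.

By \eqref{eq:energy} with $\gamma=1$, the set $\{\lfloor N\theta\rfloor:\theta\in\Theta_0\}$ has additive energy $\gtrapprox Q^3$, and its size is $Q^{1+O(\kappa)}$. By the Balog--Szemer\'edi--Gowers theorem \cite[\S2.5]{TV06}, it has a subset $\mathcal A$ with $|\mathcal A|\gtrapprox Q$ and $|\mathcal A+\mathcal A|\lessapprox Q$. Let $\Theta$ be the corresponding subset of $\Theta_0$.

For $\gamma\in\Gamma$, put $\mathcal B=\{\lfloor N\gamma\theta\rfloor:\theta\in\Theta\}$. Then $|\mathcal B+\mathcal B|\ll|\mathcal A+\mathcal A|$, and each element of $\mathcal B$ arises from $O(Q^\kappa)$ points $\theta$. By \eqref{eq:energy}, some translate of $\mathcal B$ meets $\mathcal A$ in a set $\mathcal C$ with $|\mathcal C|\gtrapprox Q$. The Pl\"unnecke--Ruzsa inequality \cite{Ru89}
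\[ |\mathcal C|\,|\mathcal A+\mathcal B|\le|\mathcal A+\mathcal C|\,|\mathcal B+\mathcal C| \]
gives $|\mathcal A+\mathcal B|\lessapprox Q$. This holds for all $\gamma\in\Gamma$, which contradicts Lemma \ref{lem:exp} when $\kappa$ is small enough.
\end{proof}

Random dilates of the set in Corollary \ref{cor:sums} fill almost all scales between $1$ and $Q$.

\begin{lemma}\label{lem:fill}
Let $n=\lceil\log_2Q\rceil$. There are an integer $j\ll\log\ell$ and a random probability measure $\mu$, supported on sums of $2uj$ powers in $[0,NQ^5]$, such that
\[ \E H_{2^a,2^{a'}}(\mu)\ge(1-\ell^{-3})(a'-a)\log2-O(1) \]
for all integers $0\le a<a'\le n$.
\end{lemma}

\begin{proof}
Let $U$ be uniform on the set in Corollary \ref{cor:sums}. Then $H_{2^{-n},1}(U)\succeq\kappa\log Q$. Apply Lemma \ref{lem:split}(c) with $\rho=(\kappa/10)^2$. There are $\gg n$ integers $i\in[-2n,-1]$ for which $U$ splits in $[2^i,2^{i+1}]$ with probability $\gg1$. Let $g_1,\dots,g_j$ be independent and uniform on $\{1,\dots,3n\}$, put $m_l=\lceil2^{g_l/c}\rceil$, and let $\mu$ be the law of $m_1^cU+\dots+m_j^cU$. Apart from $O_c(1)$ values of $g_l$, we have $2^{g_l}\le m_l^c\le2^{g_l+1}$.

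Fix an integer $b\in[0,n]$. With probability $\gg1$ over $g_l$, the system $m_l^cU$ splits in $[2^b,2^{b+2}]$ with probability $\gg1$. So $\mu$ is a mixture of translates of measures $\sigma$, each a convolution of $\nu$ uniform measures on pairs $\{0,y\}$ with $2^b\le y\le2^{b+2}$. After averaging over the $g_l$, the number $\nu$ is binomial with $j$ trials and success probability $\gg1$.

Fix a smooth function $\chi$, supported in $1/32\le|\theta|\le1/8$, with $\sum_{b\in\mathbb Z}\chi(2^b\theta)=1$ for $\theta\ne0$. On the support of $\chi(2^b\theta)$, we have
\[ |\widehat\sigma(\theta)|+2^{-b}|\widehat\sigma'(\theta)|\ll\rho_0^\nu \]
for an absolute $\rho_0<1$. Let $r=2^i$ and $F=r^{-1}(\mathbf 1_{[0,r)}-\mathbf 1_{[r,2r)})$, so that $2(1-o_r(\mu))=\|F*\mu\|_1$. Define $F_b$ by $\widehat F_b(\theta)=\widehat F(\theta)\chi(2^b\theta)$. We claim that
\begin{equation}\label{eq:L1}
\|F_b*\sigma\|_1\ll2^{-|b-i|}\rho_0^\nu.
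\end{equation}
If $\widehat\phi$ is supported in $|\theta|\le2^{-b}$, Cauchy's inequality and Plancherel's theorem give $\|\phi\|_1\ll\sup(|\widehat\phi|+2^{-b}|\widehat\phi'|)$. Now $\widehat F(\theta)$ is a constant multiple of $(e(r\theta)-1)^2/(r\theta)$, and \eqref{eq:L1} follows at once for $b\ge i$. For $b<i$, we first remove the factor $(e(r\theta)-1)^2$, which is the Fourier transform of a measure of total variation $4$.

The case $\nu=0$ of \eqref{eq:L1} holds for all $b\in\mathbb Z$, and it shows that $F=\sum_bF_b$ in $L^1$. Since $\E\rho_0^\nu\le e^{-\kappa_1j}$ for an absolute $\kappa_1>0$, we conclude that
\[ \E\big(1-o_{2^i}(\mu)\big)\ll e^{-\kappa_1j}+2^{-i}+2^{i-n}\qquad(0\le i\le n). \]
The lemma follows from Lemma \ref{lem:split}(a) with a suitable $j\ll\log\ell$.
\end{proof}

Our last lemma is an exponential sum estimate. Fix a smooth probability density $\varphi$, supported in $[1/2,2]$, with $\varphi(1)>0$. Let $\sigma_X$ be the law of $x^c$ when the integer $x$ is chosen with probability proportional to $\varphi(x/X)$. Let $\varphi_c$ be the density of $y^c$ when $y$ has density $\varphi$. Note that $\widehat\varphi_c$ is rapidly decreasing.

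\begin{lemma}\label{lem:weyl}
Let $3\le R\le c+1$, let $X$ be large, and suppose that $|\theta|X^c\le X^R$. Then
\[ \widehat\sigma_X(\theta)=\widehat\varphi_c(\theta X^c)+O_c\big(X^{-1/(20R^2)}\big). \]
\end{lemma}

\begin{proof}
Put $F=|\theta|X^c$. For $F\le X^{3/4}$, the result follows from Poisson summation and integration by parts. Otherwise, write $F=X^\alpha$, and put $k=\lceil\alpha\rceil+2$ and $\nu=(k^2-k)^{-1}$. The $k$th derivative of $\theta x^c$ has size $\asymp_cFX^{-k}$ on $[X/2,2X]$. By Heath-Brown's theorem \cite[Theorem~1]{HB17}, the sum of $e(\theta x^c)$ over any subinterval is
\[ \ll_{c,\eps}X^{1+\eps}\big((FX^{-k})^\nu+X^{-\nu}+F^{-2\nu/k}\big) \]
for every $\eps>0$. Since $k\le5\alpha$ and $k\le2R$, this is $O_c(X^{1-1/(20R^2)})$. The lemma follows by partial summation, as $\widehat\varphi_c(\theta X^c)$ is negligible in this range.
\end{proof}

\section{Proof of Theorem \ref{thm1}}

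Put $\delta=c^{-4}$. We first construct a probability measure $\lambda$, supported on sums of $s_0\ll c(\log\ell)^2$ powers, all of size $O_c(N^{1-\delta})$, such that
\begin{equation}\label{eq:mean}
\mathcal I(\lambda,1)\ll_cN^{-1+3\delta}.
\end{equation}
We then apply the Davenport--Heilbronn method to two copies of $\lambda$ and one further variable.

\subsection{The mean value estimate}

Let $\mu$ and $n$ be given by Lemma \ref{lem:fill} with $N^{1/2}$ in place of $N$. Then $\mu$ is supported on sums of $O(c(\log\ell)^2)$ powers in $[0,N^{2/3}]$, and $n\asymp\ell^{-A}\log N$. We complete $\mu$ with variables in diminishing ranges. Below $2^n$, Lemma \ref{lem:weyl} allows the ranges to shrink about $\ell$ times faster than usual. Chow and Dietmann \cite{CD26} use Weyl-type estimates of low degree for a similar purpose.

Put $a_0=\lfloor(1-\delta)\log_2N\rfloor$, and define
\[ R_k=\begin{cases}3&\text{if }a_k>n,\\ \ell&\text{if }a_k\le n,\end{cases}\qquad a_{k+1}=\lceil(1-R_k/c)a_k\rceil,\qquad r_k=2^{a_k},\qquad X_k=r_k^{1/c}. \]
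We stop at the first index $k_0$ with $r_{k_0}\le N^\delta$. There are $O(c\log\ell)$ indices with $a_k>n$ and $O(c)$ with $a_k\le n$. Also, $r_k/r_{k+1}\le X_k^{R_k}$.

For $z$ in the support of $\mu$, let $I_k(z)$ be the dyadic interval of length $r_k$ containing $z$. For $k<k_0$, put
\[ D_k(z)=\max\left(0,\ \log\frac{r_k\,\mu(I_{k+1}(z))}{r_{k+1}\,\mu(I_k(z))}\right),\qquad\nu_k(z)=\left\lceil\frac{10R_k^2D_k(z)}{\log X_k}\right\rceil. \]
We always have $\nu_k(z)\ll R_k^3$. Since $x\log(1/x)\le1$ for $x>0$,
\[ \int D_k\,d\mu\le\log(r_k/r_{k+1})-H_{r_{k+1},r_k}(\mu)+1. \]
When $a_k\le n$, Lemma \ref{lem:fill} therefore gives $\E\int\nu_k\,d\mu\ll1+R_k^3\ell^{-3}\ll1$. So we can fix $\mu$ with $\int\sum_k\nu_k\,d\mu\ll c\log\ell$. By Markov's inequality and the pigeonhole principle, there is a set $\mathcal Z$ of measure $p\gg_c1$ on which each $\nu_k(z)$ is a constant $\nu_k$, with
\[ \sum_k\nu_k\ll c\log\ell. \]

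As long as some dyadic interval $I$ of one of the lengths $r_k$, $k<k_0$, satisfies $0<\mu(\mathcal Z\cap I)<p\mu(I)/(2k_0)$, delete $I$ from $\mathcal Z$. Each interval is deleted at most once, so the total mass lost is at most $p/2$. Let $\lambda_0$ be the normalized restriction of $\mu$ to what remains, and put $B_k=X_k^{\nu_k/(10R_k^2)}$. For $z$ in the support of $\lambda_0$, we have
\[ r_{k+1}^{-1}\lambda_0(I_{k+1}(z))\ll_cB_kr_k^{-1}\lambda_0(I_k(z)). \]
Hence, for every real $x$,
\begin{equation}\label{eq:reg}
r_{k+1}^{-1}\lambda_0\big([x-r_{k+1},x+r_{k+1}]\big)\ll_cB_kr_k^{-1}\lambda_0\big([x-2r_k,x+2r_k]\big).
\end{equation}

Let $\lambda_{k+1}$ be the convolution of $\lambda_k$ with $\nu_k$ copies of $\sigma_{X_k}$. Inequality \eqref{eq:reg} is preserved when $\lambda_0$ is convolved with a probability measure. So Lemma \ref{lem:ms} gives
\[ \mathcal I(\lambda_k,r_{k+1})\ll_cB_k\,\mathcal I(\lambda_k,r_k). \]
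Put $T=N^{\delta/c^2}$. By Lemma \ref{lem:weyl}, $|\widehat\sigma_{X_k}(\theta)|^{2\nu_k}\ll_cB_k^{-1}$ for $T/r_k\le|\theta|\le1/r_{k+1}$. Therefore
\[ \mathcal I(\lambda_{k+1},r_{k+1})\ll_c\mathcal I(\lambda_k,r_k/T)+B_k^{-1}\mathcal I(\lambda_k,r_{k+1})\ll_cT\,\mathcal I(\lambda_k,r_k). \]
We have $k_0\le c^2$ and $\mathcal I(\lambda_0,r_0)\ll N^{-1+\delta}$. Thus $\lambda=\lambda_{k_0}$ satisfies $\mathcal I(\lambda,r_{k_0})\ll_cN^{-1+2\delta}$. One more application of Lemma \ref{lem:ms} proves \eqref{eq:mean}.

\medskip

In order to cover Theorem \ref{thm2} as well, let $\lambda'$ be any probability measure with $\lambda'\le10s_0\lambda$, and let $N'=N+O(s)$. By Lemma \ref{lem:ms}, \eqref{eq:mean} holds for $\lambda'$. Put $X=N^{1/c}$ and $\tau=N^{-\delta}$. We show that
\begin{equation}\label{eq:claim}
|v+v'+x^c-N'|<\tau
\end{equation}
for some $v,v'$ in the support of $\lambda'$ and some $x\in\mathbb N$. Theorem \ref{thm1} follows for $s\ge2s_0+1$: take $\lambda'=\lambda$ and $N'=N-(s-2s_0-1)$, and set the remaining variables equal to $1$.

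Let $\mathcal K$ be a smooth even probability density supported in $(-1,1)$. Let $v,v',x^c$ be independent with laws $\lambda',\lambda',\sigma_X$. Fourier inversion gives
\[ \mathcal R:=\E\,\tau^{-1}\mathcal K\left(\frac{v+v'+x^c-N'}\tau\right)=\int_{\mathbb R}\mathcal F(\theta)\widehat\sigma_X(\theta)\,d\theta, \]
where $\mathcal F(\theta)=\widehat{\mathcal K}(\tau\theta)\widehat{\lambda'}(\theta)^2e(-N'\theta)$. It suffices to prove that $\mathcal R>0$. By \eqref{eq:mean}, Lemma \ref{lem:ms} and the decay of $\widehat{\mathcal K}$,
\begin{equation}\label{eq:F}
\int_{\mathbb R}|\mathcal F(\theta)|\,d\theta\ll_cN^{-1+4\delta}.
\end{equation}

\subsection{The trivial region}

Since $\tau X$ is a positive power of $N$, the rapid decay of $\widehat{\mathcal K}$ shows that the region $|\theta|>X$ contributes $O_c(N^{-2})$ to $\mathcal R$.

\subsection{The minor arcs}

Lemma \ref{lem:weyl} with $R=c+1$ gives
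\begin{equation}\label{eq:approx}
\widehat\sigma_X(\theta)=\widehat\varphi_c(N\theta)+O_c(N^{-5\delta})\qquad(|\theta|\le X),
\end{equation}
because $20c(c+1)^2\le c^4/5$. On the set $X^{1/2}N^{-1}\le|\theta|\le X$, we therefore have $\widehat\sigma_X(\theta)\ll_cN^{-5\delta}$. By \eqref{eq:F}, this set contributes $O_c(N^{-1-\delta})$.

\subsection{The major arc}

For $|\theta|<X^{1/2}N^{-1}$, we use \eqref{eq:approx} to replace $\widehat\sigma_X(\theta)$ by $\widehat\varphi_c(N\theta)$, and we then extend the integral to $\mathbb R$. By \eqref{eq:F}, both steps cost $O_c(N^{-1-\delta})$. Fourier inversion now gives
\[ \mathcal R=\frac1N\,\E\int\varphi_c\left(\frac{N'-v-v'+\tau y}N\right)\mathcal K(y)\,dy+O_c(N^{-1-\delta}). \]
The argument of $\varphi_c$ tends to $1$ uniformly as $N\to\infty$, and $\varphi_c(1)>0$. Hence $\mathcal R\gg_cN^{-1}$. This proves \eqref{eq:claim} and Theorem \ref{thm1}.

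\section{Proof of Theorem \ref{thm2}}

Let $N$ be a large integer. For each $v$ in the support of $\lambda$, fix a representation $v=x_1^c+\dots+x_{s_0}^c$, and put $[v]=\lfloor x_1^c\rfloor+\dots+\lfloor x_{s_0}^c\rfloor$. Then $0\le v-[v]<s_0$. So, for some $\phi\in[0,s_0)$, the set of $v$ with $\phi\le v-[v]<\phi+1/10$ has measure at least $1/(10s_0)$. Let $\lambda'$ be the normalized restriction of $\lambda$ to this set, and put
\[ N_0=N-(s-2s_0-1),\qquad N'=N_0+2\phi+\tfrac12. \]
A solution of \eqref{eq:claim} satisfies
\[ \tfrac3{10}-\tau<x^c-\big(N_0-[v]-[v']\big)<\tfrac12+\tau. \]
Hence $[v]+[v']+\lfloor x^c\rfloor=N_0$. Setting the remaining $s-2s_0-1$ variables equal to $1$, we obtain a solution of \eqref{eq:i.2}.

\end{document}
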